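\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newenvironment{pf}{\paragraph{{\sc Proof}}}{\qed\par\medskip}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\mathbf k}
\newcommand{\bfI}{\mathbf I}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\ot}{\otimes}
\newcommand{\DD}{\Delta_D}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\wU}{\widehat U}

\title[Coproducts for shifted quantum affine algebras]
{Coproducts and associators for shifted quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

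\begin{document}

\begin{abstract}
Let $\g$ be a complex simple Lie algebra, and $U_\mu$ the shifted quantum
affine algebra attached to a coweight $\mu$. We extend the Drinfeld--Jimbo
coproduct to homomorphisms $U_{\mu'+\mu''}\to U_{\mu'}\ot U_{\mu''}$, and show
that these descend to the truncated algebras. This proves two conjectures of
Finkelberg and Tsymbaliuk in all types. We also construct an associator for
these homomorphisms, which makes the shifted category $\mathcal O$ monoidal.
The proofs rely on a twist which is unaffected by the shift. One lemma uses an
adjoint form of the abelian description of the lattice operators found by
Gautam and Toledano Laredo.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

Let $\g$ be a complex simple Lie algebra. Finkelberg and Tsymbaliuk \cite{FT}
attach to each coweight $\mu$ of $\g$ a \emph{shifted quantum affine algebra}
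$U_\mu$. It is obtained from the loop presentation of $U_q(L\g)$ by changing
the order at $z=0$ of the currents $\psi_i^-(z)$. These algebras map to
quantised $K$--theoretic Coulomb branches, and their representations are closely
tied to cluster algebras \cite{He,GHL}.

The Drinfeld--Jimbo coproduct of $U_q(L\g)$ is defined on Chevalley generators,
which $U_\mu$ lacks. It was nevertheless conjectured in \cite{FT} that it extends
to homomorphisms
\[\Delta:U_{\mu'+\mu''}\longrightarrow U_{\mu'}\ot U_{\mu''}\]
and that these descend to the truncated algebras. The homomorphisms were
constructed there for $\g=\mathfrak{sl}_n$, from explicit formulae. In other
types, the representation theory of $U_\mu$ was developed with a substitute, the
fusion product \cite{He}.

\subsection{}

In this paper we prove both conjectures for every $\g$. The resulting maps are
not coassociative, a phenomenon already observed for shifted Yangians
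\cite{FKPRW}. We show that the two iterated coproducts are conjugate under a
canonical associator which satisfies the pentagon identity.

\subsection{The lattice}\label{ss:lattice}Lattice operators are studied in the work of Gautam and Toledano Laredo \cite{GTL} on the
quantum Weyl group of $U_q(L\g)$. They prove that the Chari--Pressley series,
which are built from the commuting loop generators, are rational on
finite--dimensional representations, and that their normalised limits are the
lattice operators of the affine braid group \cite[\S 1.6]{GTL}. They deduce
that the lattice is group--like for Drinfeld's topological coproduct $\DD$, up
to a spectral shift \cite[\S 1.9]{GTL}.

These two results have adjoint forms, which make sense for any $\mu$ and
without a braid group action; the first is used in Lemma \ref{ss:rigid}. Conjugation by a suitable series $T_i(u)$ in the
commuting generators is polynomial in $u$ on the positive half of $U_\mu$, and
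its leading coefficient is a lattice automorphism. Further, $\DD$ commutes with
the lattice, and is obtained from the Drinfeld--Jimbo coproduct by forcing it
to do so.

\subsection{The coproduct}\label{ss:thmA}

We refer to Section \ref{sec:background} for notation. The subalgebras $U^>$ and
$U^<$ generated by the $E_{i,r}$ and by the $F_{i,r}$ do not depend on $\mu$. Set
$\N=U^>\ot U^<$. If $p=(p_i)$ is a tuple of polynomials in $z^{-1}$, the shift
homomorphism $\iota^E_p$ (resp. $\iota^F_p$) multiplies $\psi_i^\pm(z)$ and
$E_i(z)$ (resp. $F_i(z)$) by $p_i$.

\begin{thm}
For all coweights $\mu',\mu''$ there is an algebra homomorphism
$\Delta=\Delta_{\mu',\mu''}:U_{\mu'+\mu''}\to U_{\mu'}\ot U_{\mu''}$, preserving
weights and degrees, such that the following hold.
\begin{enumerate}
\item $\Delta_{0,0}$ induces the Drinfeld--Jimbo coproduct of $U_q(L\g)$.
\item There are series, independent of $\mu'$ and $\mu''$,
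\begin{gather*}
B_i^+\in\N[\![z^{-1}]\!],\quad B_i^-\in z\N[\![z]\!],\quad
C_i^+\in z^{-1}\N[\![z^{-1}]\!],\quad C_i^-\in\N[\![z]\!]
\end{gather*}
and $G_i^\pm\in 1+z^{\mp1}\N[\![z^{\mp1}]\!]$ such that
\begin{align}
\Delta(E_i(z))&=1\ot E_i(z)+\textstyle\sum_\pm B_i^\pm(z)\,(1\ot\psi_i^\pm(z))
\label{eq:E}\\
\Delta(F_i(z))&=F_i(z)\ot1+\textstyle\sum_\pm(\psi_i^\pm(z)\ot1)\,C_i^\pm(z)
\label{eq:F}\\
\Delta(\psi_i^\pm(z))&=(1\ot\psi_i^\pm(z))\,G_i^\pm(z)\,(\psi_i^\pm(z)\ot1)
\label{eq:psi}
\end{align}
\item $(\iota^F_p\ot\iota^E_{p'})\circ\Delta=\Delta\circ\iota^F_p\iota^E_{p'}$ for
all $p,p'$. Together with $\Delta_{0,0}$, this determines the family
$(\Delta_{\mu',\mu''})$.
\end{enumerate}
\end{thm}

\subsection{The associator}\label{ss:thmB}

Call a formal sum \emph{height--finite} if it has finitely many terms in each
height (see \ref{ss:completions}).

\begin{thm}
For each coweight $\nu$ there is a height--finite series $\Phi_\nu$ in
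$U^>\ot U_\nu\ot U^<$ with the following properties.
\begin{enumerate}
\item The first tensor factor of every term of $\Phi_\nu-1$ has non--zero
weight. For all $\mu',\mu''$ and $y\in U_{\mu'+\nu+\mu''}$,
\[(1\ot\Delta)\Delta(y)=\Phi_\nu\cdot(\Delta\ot1)\Delta(y)\cdot\Phi_\nu^{-1}\]
over $U_{\mu'}\ot U_\nu\ot U_{\mu''}$. These conditions determine $\Phi_\nu$.
\item The pentagon identity holds over $U^>\ot U_\nu\ot U_{\nu'}\ot U^<$:
\[(1\ot1\ot\Delta)(\Phi_\nu)\,(\Delta\ot1\ot1)(\Phi_{\nu'})=
(1\ot\Phi_{\nu'})\,(1\ot\Delta\ot1)(\Phi_{\nu+\nu'})\,(\Phi_\nu\ot1)\]
\item $\Phi_\nu=1$, equivalently the two iterated coproducts in (1) agree, if and
only if $\nu$ is antidominant.
\end{enumerate}
\end{thm}

It follows that Hernandez's category $\mathcal O^{sh}=\bigoplus_\mu\mathcal O_\mu$
is monoidal (Corollary \ref{ss:monoidal}). To our knowledge, this is new even
for $\g=\mathfrak{sl}_2$.

\subsection{Truncations}\label{ss:thmC}

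Let $\lambda$ be a dominant coweight such that $\lambda-\mu$ is a sum of simple
coroots. The adjoint form $\wU^\lambda_\mu$ of $U_\mu$ has two truncations
$\wU^\lambda_\mu\to\widetilde\A^\lambda_\mu\to\A^\lambda_\mu$. The first is
defined by explicit relations, and the second is the image of a representation
by difference operators (see \ref{ss:trunc}).

\begin{thm}
If $(\lambda,\mu)=(\lambda',\mu')+(\lambda'',\mu'')$ is a sum of two such pairs,
then $\Delta$ extends to the adjoint forms and induces homomorphisms
\[\widetilde\A^\lambda_\mu\to\widetilde\A^{\lambda'}_{\mu'}\ot
\widetilde\A^{\lambda''}_{\mu''}\qquad\text{and}\qquad
\A^\lambda_\mu\to\A^{\lambda'}_{\mu'}\ot\A^{\lambda''}_{\mu''}\]
The second one is injective.
\end{thm}

As an application, $\A^\lambda_\mu$ embeds into a quantum torus, with no
denominators (Corollary \ref{ss:torus}). For simply--laced $\g$, realisations of
this kind are known from the cluster theory of Coulomb branches \cite{SS}.

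\subsection{Comparison with earlier work}

\begin{enumerate}
\item Coproducts for shifted Yangians were constructed in \cite{FKPRW}, and are
used in \cite{HZ}. See also \cite{KLLPW} for the category $\mathcal O$ of their
truncations. We borrow from \cite{FKPRW} the idea of reducing to antidominant
shifts through shift homomorphisms.
\item In the unshifted case, the twist relating $\Delta$ and $\DD$ is due to
Khoroshkin and Tolstoy \cite{KT}, see also \cite{EKP}. Its Yangian counterpart is
characterised in \cite{GTLW} by an intertwining equation for the commuting
generators, and Lemma \ref{ss:rigid} is in the same spirit. Negu\c{t} \cite{Ne}
has defined coproducts of Drinfeld--Jimbo type for general quantum loop algebras.
\item The series $T_i(u)$ go back to Frenkel and Hernandez \cite{FH}. Zhang
\cite{Zh} proved that their coproducts factor through polynomial \emph{Theta
series}, and Lemma \ref{ss:Xi} is a form of his result. He obtained associators
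for shifted Yangians when the middle module is one--dimensional. Theorem
\ref{ss:thmB} imposes no such restriction.
\item We do not treat integral forms or Yangians, nor the question of whether
$\widetilde\A^\lambda_\mu=\A^\lambda_\mu$.
\end{enumerate}

\subsection{Idea of the proofs}

Averaging over the lattice produces a twist $\Theta$ with
$\Delta=\Theta\DD\Theta^{-1}$ on $U_q(L\g)$. Since $\Theta$ involves only $U^>$
and $U^<$, the same formula defines a homomorphism from any $U_\mu$ to a
completion, and the point is to show that its values are finite sums. This is
read off from the unshifted case, because the currents $\psi_i^\pm(z)$ enter the
formula linearly. The associator measures the failure of $\Theta$ to be a
cocycle. It is finite because of the polynomiality of $T_i(u)$, and unique
because the leading coefficient of that polynomial is invertible.

\subsection{Outline of the paper}

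Section \ref{sec:background} fixes notation. Section \ref{sec:lattice} contains
what we need about the lattice. Theorems \ref{ss:thmA}, \ref{ss:thmB} and
\ref{ss:thmC} are proved in Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:C}
respectively.

\section{Background and notations}\label{sec:background}

\subsection{Shifted quantum affine algebras}\label{ss:def}

The ground field $\kk$ is either $\C(q)$, or $\C$ with $q\in\C^\times$ of infinite
order. Let $(c_{ij})_{i,j\in\bfI}$, $c_{ij}=\alpha_j(\alpha_i^\vee)$, be the Cartan
matrix of $\g$, and $d_i$ its symmetrising integers. Set $q_i=q^{d_i}$,
$\kappa_i=q_i-q_i^{-1}$ and $[n]_i=(q_i^n-q_i^{-n})/\kappa_i$. For a coweight
$\mu$, write $\mu_i=\alpha_i(\mu)$.

The algebra $U_\mu$ is generated by the coefficients of
\begin{align*}
E_i(z)&=\sum_{r\in\Z}E_{i,r}z^{-r}&
\psi_i^+(z)&=\sum_{r\geq0}\psi^+_{i,r}z^{-r}\\
F_i(z)&=\sum_{r\in\Z}F_{i,r}z^{-r}&
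\psi_i^-(z)&=\sum_{r\leq\mu_i}\psi^-_{i,r}z^{-r}
\end{align*}
and the inverses of $\psi^+_{i,0}$ and $\psi^-_{i,\mu_i}$. We set
$\psi^\pm_{i,r}=0$ outside the indicated ranges. The $\psi^\pm_{i,r}$ commute. If
$g_{ij}=(q_i^{c_{ij}}z-z')/(z-q_i^{c_{ij}}z')$, expanded in $z^{\mp1}$, then
\begin{gather}
\psi_i^\pm(z)E_j(z')=g_{ij}\,E_j(z')\psi_i^\pm(z),\qquad
\psi_i^\pm(z)F_j(z')=g_{ij}^{-1}F_j(z')\psi_i^\pm(z)\label{eq:psiE}\\
[E_{i,r},F_{j,s}]=\delta_{ij}\,(\psi^+_{i,r+s}-\psi^-_{i,r+s})/\kappa_i
\label{eq:EF}\\
(z-q_i^{c_{ij}}z')E_i(z)E_j(z')=(q_i^{c_{ij}}z-z')E_j(z')E_i(z)\label{eq:EE}
\end{gather}
The $F_i(z)$ satisfy \eqref{eq:EE} with $q$ inverted, and both families satisfy
the loop Serre relations. This is the algebra $U^{sc}_{0,\mu}$ of \cite{FT}.

By \cite[\S5]{FT} (see also \cite{He}), multiplication
$U^>\ot U_\mu^0\ot U^<\to U_\mu$ is bijective, in either order of $U^>$ and $U^<$.
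Here $U^>,U^<$ are presented by the quadratic and Serre relations, and $U^0_\mu$
is the polynomial algebra in the $\psi^\pm_{i,r}$ with the leading coefficients
inverted.

The elements $\gamma_i=\psi^+_{i,0}\psi^-_{i,0}$ are central in $U_0$. The
quotient by the relations $\gamma_i=1$ is the quantum loop algebra
$U=U_q(L\g)$, and we write $K_i=\psi^+_{i,0}\in U$.

\subsection{Gradings and shift homomorphisms}\label{ss:shift}

We use three gradings on $U_\mu$. A generator with second index $r$ has
\emph{degree} $r$. The \emph{weights} of $E_{i,r},F_{i,r},\psi^\pm_{i,r}$ are
$\alpha_i,-\alpha_i,0$, and their \emph{types} are $0,\alpha_i,\alpha_i$. For
$\beta=\sum\beta_i\alpha_i$, we set $\hgt\beta=\sum\beta_i$.

Let $p_i\in1+z^{-1}\kk[z^{-1}]$, and let $\deg p$ be the coweight whose $i$th
component is the degree of $p_i$ in $z^{-1}$. The homomorphisms
$\iota^E_p,\iota^F_p:U_\mu\to U_{\mu-\deg p}$ were described in \ref{ss:thmA};
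the first fixes $U^<$, and the second fixes $U^>$. They are injective. Indeed,
they restrict to isomorphisms $U^0_\mu\to U^0_{\mu-\deg p}$, and on $U^>$ and
$U^<$ they differ from the identity by terms of lower degree.

\subsection{Completions}\label{ss:completions}

If $y_1,\dots,y_n$ are homogeneous, define the \emph{height} and the \emph{depth}
of $y_1\ot\cdots\ot y_n$ to be
\[\sum_{j}(n-j)\hgt(\operatorname{wt}y_j)\qquad\text{and}\qquad
\sum_j(n-j)\deg y_j\]
We complete a tensor product of our algebras by allowing formal sums
$X=\sum X_{h,d}$, where $X_{h,d}$ is a finite tensor of height $h$ and depth $d$,
$h$ is bounded below, and $d$ is bounded below for each $h$. The completion is an
algebra, in which $1+(\text{terms of positive height})$ is invertible. We say that
$X$ is \emph{finite} if it lies in the ordinary tensor product, and
\emph{height--finite} if $\sum_dX_{h,d}$ is finite for each $h$.

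\subsection{The Drinfeld coproduct}

The formulae
\begin{equation}\label{eq:DD}
\begin{gathered}
\DD(E_i(z))=1\ot E_i(z)+E_i(z)\ot\psi_i^-(z)\\
\DD(F_i(z))=F_i(z)\ot1+\psi_i^+(z)\ot F_i(z)\\
\DD(\psi_i^\pm(z))=\psi_i^\pm(z)\ot\psi_i^\pm(z)
\end{gathered}
\end{equation}
define a homomorphism from $U_{\mu'+\mu''}$ to the completion of
$U_{\mu'}\ot U_{\mu''}$, and similarly for $U$ (\cite[\S10]{FT}, \cite{He}; the
deformation parameter of \cite{He} records the depth). They show that
$(\DD\ot1)\DD=(1\ot\DD)\DD$, and we denote this map by $\DD^{(2)}$.

\section{Lattice operators}\label{sec:lattice}

\subsection{The series $T_i(u)$}\label{ss:T}

The \emph{lattice automorphism} $\sigma_i$ of $U_\mu$ maps $E_{i,r}$ to
$E_{i,r+1}$ and $F_{i,r}$ to $F_{i,r-1}$, and fixes the other generators. Set
$\sigma=\prod_i\sigma_i$.

Write $\psi_j^-(z)=\psi^-_{j,\mu_j}z^{-\mu_j}\exp(-\kappa_j\sum_{k\geq1}
H_{j,-k}z^k)$. By \eqref{eq:psiE},
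\[[H_{j,-k},E_{l,r}]=\frac{[kc_{jl}]_j}{k}E_{l,r-k}\]
and $F_{l,r}$ satisfies the same relation with the opposite sign. The matrix
$([kc_{jl}]_j)$ is invertible. Hence there are linear combinations $h_{i,k}$ of
the $H_{j,-k}$ such that
\[[h_{i,k},E_{l,r}]=\delta_{il}E_{l,r-k}\qquad\text{and}\qquad
[h_{i,k},F_{l,r}]=-\delta_{il}F_{l,r-k}\]
They are primitive for $\DD$. Set $T_i(u)=\exp(-\sum_{k\geq1}h_{i,k}u^k/k)$.

\begin{lem}
$\Ad T_i(u)$ multiplies $E_i(z)$ by $1-u/z$ and $F_i(z)$ by $(1-u/z)^{-1}$, and
fixes the other currents. Its restriction to $U^>_\beta$ is a polynomial in $u$ of
degree $\beta_i$, with leading coefficient $(-1)^{\beta_i}\sigma_i^{-1}$.
\end{lem}
\begin{pf}
The operator $[h_{i,k},-]$ multiplies $E_i(z)$ by $z^{-k}$, which gives the first
claim. In particular $E_{i,r}\mapsto E_{i,r}-uE_{i,r-1}$, which gives the second.
\end{pf}

This is the adjoint form of the abelian formula of \cite{GTL}.

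\subsection{Rigidity}\label{ss:rigid}

Consider the completion of $U_{\nu_1}\ot\cdots\ot U_{\nu_n}$ or of $U^{\ot n}$,
where $n\geq2$. Denote by $h_{i,k}^{(j)}$ the element $h_{i,k}$ of the $j$th factor.

\begin{lem}
Let $X$ be an element whose first tensor factors lie in
$\bigoplus_{\beta\neq0}U^>_\beta$. Suppose that, for all $i$ and $k$, it commutes
with an element of the form $\sum_jh_{i,k}^{(j)}+(\text{terms of positive height})$.
Then $X=0$.
\end{lem}
\begin{pf}
If $X\neq0$, its component of lowest height commutes with $\sum_jh^{(j)}_{i,k}$.
Let $x\neq0$ be the part of lowest depth of that component. Since $h^{(j)}_{i,k}$
has depth $-k(n-j)$, we get $[h^{(1)}_{i,k},x]=0$ for all $i,k$. Thus
$\Ad T_i(u)$, acting on the first factor, fixes the part $x_\beta$ of $x$ with
first factor in $U^>_\beta$. Choose $i$ such that $\beta_i>0$, and take the
coefficient of $u^{\beta_i}$. By Lemma \ref{ss:T}, $\sigma_i^{-1}$ kills
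$x_\beta$. So $x_\beta=0$ for all $\beta$, a contradiction.
\end{pf}

\subsection{The braid group}\label{ss:braid}

The algebra $U$ has Chevalley generators $\E_j,\F_j,\K_j^{\pm1}$, where
$j\in\bfI\sqcup\{0\}$. For $j\in\bfI$ they are $E_{j,0},F_{j,0},K_j^{\pm1}$, while
$\E_0$ and $\F_0$ have degrees $1$ and $-1$. As in \cite{FT}, the
Drinfeld--Jimbo coproduct is given by $\Delta(\K_j)=\K_j\ot\K_j$ and
\begin{equation}\label{eq:DJ}
\Delta(\E_j)=\E_j\ot\K_j+1\ot\E_j,\qquad
\Delta(\F_j)=\F_j\ot1+\K_j^{-1}\ot\F_j
\end{equation}
Let $\mathsf T_j$ be Lusztig's automorphism $T''_{j,1}$. Let
$t=\tau s_{j_1}\cdots s_{j_N}$ be a reduced expression of the translation by
$\rho^\vee$, where $\tau$ is a diagram automorphism. We use the following facts.
The first three are in \cite{Be1,Be2,Da}, and the last one is
\cite[Prop.~37.3.2]{Lu}, with the two factors exchanged.

\begin{enumerate}
\item[(a)] For $r>0$, $F_{i,r}$ lies in the Hopf subalgebra generated by the
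$\E_j,\K_j^{\pm1}$, and $E_{i,-r}$ in the one generated by the $\F_j,\K_j^{\pm1}$.
\item[(b)] $\tau\mathsf T_{j_1}\cdots\mathsf T_{j_N}=\sigma^{-1}$, up to an
automorphism which multiplies each weight space by a sign.
\item[(c)] The root vectors
$\mathsf T_{j_N}^{-1}\cdots\mathsf T_{j_{k+1}}^{-1}(\E_{j_k})$ are indexed by their
weights and degrees $(\alpha,n)$, where $\alpha$ is a positive root of $\g$ and
$0\leq n<\hgt\alpha$. They are polynomials in the $E_{i,r}$ with $r\geq0$, and the
one indexed by $(\alpha_i,0)$ is $E_{i,0}$. The same holds for the root vectors
built from the $\F_{j_k}$, with opposite weights and degrees, and with the
$F_{i,r}$, $r\leq0$.
\item[(d)] $(\mathsf T_j^{-1}\ot\mathsf T_j^{-1})\Delta(\mathsf T_jy)=
R_j\Delta(y)R_j^{-1}$, where
\[R_j=\sum_{n\geq0}q_j^{n(n-1)/2}\frac{\kappa_j^n}{[n]_j!}\,\E_j^n\ot\F_j^n\]
\end{enumerate}

Iterating (d) and using (b), we obtain
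\begin{equation}\label{eq:L1}
(\sigma\ot\sigma)\Delta(\sigma^{-1}y)=L_1\Delta(y)L_1^{-1}
\end{equation}
where $L_1$ is an ordered product of $q$--exponentials of the root vectors in (c).
It is a height--finite series in $\N$, and
$L_1=1+\sum_i\kappa_iE_{i,0}\ot F_{i,0}$ modulo terms of height at least $2$.

\subsection{The twist}\label{ss:twist}

The terms of height $h$ of $(\sigma\ot\sigma)^n(L_1)$ have depth at least $nh$. The
product
\[L=\cdots(\sigma\ot\sigma)^2(L_1)\cdot(\sigma\ot\sigma)(L_1)\cdot L_1\]
therefore converges in the completion of $\N$. Set $\Theta=L^{-1}$. It has total
weight and total degree zero. Its first factors are polynomials in the $E_{i,r}$
with $r\geq0$, its second factors are polynomials in the $F_{i,r}$ with $r\leq0$,
and
\begin{equation}\label{eq:Theta1}
\Theta=1-\sum_{i\in\bfI}\kappa_i\sum_{r\geq0}E_{i,r}\ot F_{i,-r}+
(\text{terms of height}\geq2)
\end{equation}
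The following is the theorem of Khoroshkin and Tolstoy \cite{KT,EKP}. We include a
proof in our conventions.

\begin{prop}
$\Delta(y)=\Theta\DD(y)\Theta^{-1}$ for all $y\in U$.
\end{prop}
\begin{pf}
Set $\Delta'=L\Delta L^{-1}$. Since $L=(\sigma\ot\sigma)(L)L_1$, \eqref{eq:L1}
gives $\Delta'\sigma=(\sigma\ot\sigma)\Delta'$. The same identity holds for $\DD$.
Both maps send $K_i$ to $K_i\ot K_i$, so it suffices to compare them on $E_{i,0}$
and $F_{i,0}$.

Suppose that $\Delta'(E_{i,0})$ has a non--zero component of height $h$, with lowest
depth $d$. The corresponding component of $\Delta'(E_{i,r})$ then has lowest depth
$d+rh$. For $r<0$, (a) shows that all terms of $\Delta(E_{i,r})$, and hence of
$\Delta'(E_{i,r})$, have depth at least $r$. Letting $r\to-\infty$ gives $h\leq1$.
Similarly, for $r<0$ all terms of
$\Delta'(F_{i,-r})=(\sigma\ot\sigma)^r\Delta'(F_{i,0})$ have non--negative depth, so
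$\Delta'(F_{i,0})$ has only terms of height $h\leq0$.

Consequently only the terms of height at most $1$ of $L$ contribute. By
\eqref{eq:DJ}, \eqref{eq:Theta1} and \eqref{eq:EF},
\begin{align*}
\Delta'(E_{i,0})&=1\ot E_{i,0}+E_{i,0}\ot K_i-
\sum_{r\geq0}E_{i,r}\ot(\psi^+_{i,-r}-\psi^-_{i,-r})=\DD(E_{i,0})\\
\Delta'(F_{i,0})&=F_{i,0}\ot1+K_i^{-1}\ot F_{i,0}+
\sum_{r\geq0}(\psi^+_{i,r}-\psi^-_{i,r})\ot F_{i,-r}=\DD(F_{i,0})
\end{align*}
\end{pf}

\subsection{Polynomiality}\label{ss:Xi}

Fix $i\in\bfI$. Let $e_u$ and $f_u$ be the endomorphisms of $U^>$ and $U^<$ which
multiply $E_i(z)$ and $F_i(z)$ respectively by $1-u/z$, and fix the other currents.
Define
\[\Xi_i(u)=(e_u\ot1)(\Theta)\cdot(1\ot f_u)(\Theta)^{-1}\]

\begin{lem}
Each height component of $\Xi_i(u)$ lies in $\N[u]$.
\end{lem}
\begin{pf}
The component of height $h$ is a polynomial in $u$ of degree at most $h$, with
coefficients in the completion of $\N$. Work in $U$, and set $T=T_i(u)$. By Lemma
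\ref{ss:T}, $e_u=\Ad T$ and $f_u=\Ad T^{-1}$. By Proposition \ref{ss:twist},
$\Delta(T)=\Theta(T\ot T)\Theta^{-1}$. Therefore
\[\Xi_i(u)=(T\ot1)\,\Delta(T)^{-1}\,(1\ot T)\]
and the coefficient of each power of $u$ on the right is finite.
\end{pf}

\section{Proof of Theorem \ref{ss:thmA}}\label{sec:A}

\subsection{Definition of $\Delta$}\label{ss:defDelta}

Since $\N\subset U_{\mu'}\ot U_{\mu''}$, we may define a homomorphism from
$U_{\mu'+\mu''}$ to the completion of $U_{\mu'}\ot U_{\mu''}$ by
\begin{equation}\label{eq:def}
\Delta(y)=\Theta\,\DD(y)\,\Theta^{-1}
\end{equation}
It preserves weights and degrees, and (1) holds by Proposition \ref{ss:twist}. We
first show that \eqref{eq:E}--\eqref{eq:psi} hold with series whose coefficients lie
in the completion of $\N$, and are the same for all $\mu',\mu''$ and for $U$.

By \eqref{eq:psiE}, $\Ad\psi_i^\pm(z)$ maps $U^<$ to $U^<[\![z^{\mp1}]\!]$ and $U^>$
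to $U^>[\![z^{\mp1}]\!]$, by formulae which do not involve the shift. Moreover
$\kappa_i[E_i(z),F_{i,r}]=z^r(\psi_i^+(z)-\psi_i^-(z))$. Write $y\in U^<$ as a
polynomial in the generators, and apply the Leibniz rule. This gives
\[[y,E_i(z)]=\textstyle\sum_\pm\partial^\pm(y)\,\psi_i^\pm(z)\]
where $\partial^\pm(y)\in U^<(\!(z^{\mp1})\!)$ does not depend on the shift. Hence
\eqref{eq:E} holds with
\begin{align*}
B_i^+(z)&=(1\ot\partial^+)(\Theta)\cdot(1\ot\Ad\psi_i^+(z))(\Theta^{-1})\\
B_i^-(z)&=\bigl((1\ot\partial^-)(\Theta)+\Theta\,(E_i(z)\ot1)\bigr)\cdot
(1\ot\Ad\psi_i^-(z))(\Theta^{-1})
\end{align*}
These have positive height. Their components with a given weight and degree in the
first factor lie in $\N(\!(z^{\mp1})\!)$, so that the products in \eqref{eq:E} are
defined.

Equation \eqref{eq:F} is obtained in the same way. One commutes $F_i(z)\ot1$ past
the first factor of $\Theta$, moves $\psi_i^\pm(z)\ot1$ to the left, and groups terms
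by the weight and degree of the second factor. Finally, \eqref{eq:psi} holds with
\[G_i^\pm(z)=(1\ot\Ad\psi_i^\pm(z)^{-1})(\Theta)\cdot
(\Ad\psi_i^\pm(z)\ot1)(\Theta^{-1})\]
Its constant term is $1$ because $\Theta$ has total weight zero.

\subsection{Finiteness}

Write $B_i^\pm(z)=\sum_nB_n^\pm z^{-n}$. In $U$, equation \eqref{eq:E} reads
\[\Delta(E_{i,r})=1\ot E_{i,r}+\sum_{s\geq0}B^+_{r-s}(1\ot\psi^+_{i,s})+
\sum_{s\geq0}B^-_{r+s}(1\ot\psi^-_{i,-s})\]
By the triangular decomposition, the elements $\psi^+_{i,s}$ and $\psi^-_{i,-s}$,
$s\geq0$, are linearly independent over $U^<$. Thus, if a component of
$\Delta(E_{i,r})$ of given positive height and given depth vanishes, so do the
corresponding components of all the $B^+_{r-s}$ and $B^-_{r+s}$.

On $U$, $\Delta$ is the Drinfeld--Jimbo coproduct, so $\Delta(E_{i,r})$ is finite.
Taking $s=0$, we see that every $B_r^\pm$ is finite. Taking $r=0$ and comparing with
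\eqref{eq:DJ}, we see that $B_n^+=0$ for $n<0$, and $B_n^-=0$ for $n\geq0$.

The same argument applied to \eqref{eq:F} shows that the coefficients $C_n^\pm$ of
$C_i^\pm(z)$ are finite, that $C_n^+=0$ for $n\leq0$, and that $C_n^-=0$ for $n>0$.
The coefficients of
\[G_i^\pm(z)=(1\ot\psi_i^\pm(z))^{-1}\Delta(\psi_i^\pm(z))(\psi_i^\pm(z)\ot1)^{-1}\]
are finite in $U\ot U$ as well. The series therefore have the form stated in (2).

For arbitrary $\mu',\mu''$, each product in \eqref{eq:E}--\eqref{eq:psi} now involves
Laurent series in the same variable $z^{\mp1}$, with finite coefficients. So
$\Delta$ is finite on all the coefficients of the currents. The leading
coefficients of $\psi_i^\pm(z)$ are group--like, which takes care of their inverses.
Hence $\Delta$ takes values in $U_{\mu'}\ot U_{\mu''}$, and (2) is proved.

\subsection{Shift homomorphisms}

The map $\iota_p^F\ot\iota^E_{p'}$ fixes $\N$. It therefore multiplies the
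right--hand sides of \eqref{eq:E}, \eqref{eq:F} and \eqref{eq:psi} by $p'_i$, $p_i$
and $p_ip_i'$ respectively. This is the identity in (3).

Assume that $\mu',\mu''$ are antidominant. Take $p_i=(1-a/z)^{-\mu'_i}$ and
$p'_i=(1-a/z)^{-\mu''_i}$. The polynomials $p_ip_i'$ obtained for $a=1$ and $a=2$
are coprime, so the images of the two maps
$\iota^F_p\iota^E_{p'}:U_0\to U_{\mu'+\mu''}$ generate $U_{\mu'+\mu''}$. Thus
$\Delta_{0,0}$ determines $\Delta_{\mu',\mu''}$. The general case follows, since
shift homomorphisms are injective. This completes the proof of Theorem
\ref{ss:thmA}.

For a family which preserves degrees, the identity (3) for powers of $1-z^{-1}$
implies it for powers of $1-a/z$. The former are the shift homomorphisms used in
\cite{FT}, so compatibility with these already determines the family.

\section{Proof of Theorem \ref{ss:thmB}}\label{sec:B}

\subsection{Definition of $\Phi_\nu$}\label{ss:J}

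By \eqref{eq:DD} and \eqref{eq:E}, $\DD$ and $\Delta$ map $U^>$ to
$U^>\ot U_\nu$ (completed in the first case), by formulae which involve only the
second shift $\nu$. Similarly, they map $U^<$ to $U_\nu\ot U^<$. Set
\[J^L_\nu=\Theta_{12}\cdot(\DD\ot1)(\Theta),\qquad
J^R_\nu=\Theta_{23}\cdot(1\ot\DD)(\Theta),\qquad
\Phi_\nu=J_\nu^R\,(J_\nu^L)^{-1}\]
These converge in the completion of $U^>\ot U_\nu\ot U^<$. Indeed, consider a term of
$\Theta$ of height $h$ and depth $d$, and let $b=\max(0,\max_i\nu_i)$. By the
description of $\Theta$ in \ref{ss:twist}, its images under $\DD\ot1$ and $1\ot\DD$
have height at least $h$ and depth at least $d-bh$.

All three elements have total weight and total degree zero. The following
properties are read off from \eqref{eq:DD}.
\begin{enumerate}
\item[(i)] In a term whose first factor has weight $\beta$, the middle factor has
type $\beta$, and is a polynomial in the $E_{i,r},F_{i,r},\psi^\pm_{i,r}$, with no
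inverses.
\item[(ii)] The terms of $J^L_\nu$, and those of $J^R_\nu$, whose first factor has
weight zero add up to $\Theta_{23}$.
\end{enumerate}
Applying $\DD\ot1$ and $1\ot\DD$ to $\Delta(y)\Theta=\Theta\DD(y)$, and using
\eqref{eq:def}, gives
\begin{equation}\label{eq:iter}
(\Delta\ot1)\Delta=\Ad(J^L_\nu)\circ\DD^{(2)}\qquad\text{and}\qquad
(1\ot\Delta)\Delta=\Ad(J^R_\nu)\circ\DD^{(2)}
\end{equation}
Together with (ii), this proves the two properties in (1).

By \eqref{eq:def}, $\Delta(h_{i,k})$ is equal to $h_{i,k}\ot1+1\ot h_{i,k}$ plus
terms in $U^>_\beta\ot U^<_{-\beta}$ with $\beta\neq0$. Applying $\Delta$ repeatedly
to the first factor therefore produces elements of the form required by Lemma
\ref{ss:rigid}. If $\Phi'$ also satisfies (1), that lemma applies to
$\Phi_\nu^{-1}\Phi'-1$, and $\Phi'=\Phi_\nu$. In particular, the two iterated
coproducts agree if and only if $\Phi_\nu=1$.

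\subsection{Antidominant shifts}

The Drinfeld--Jimbo coproduct is coassociative. By \eqref{eq:iter}, the image of
$(J_0^L)^{-1}J_0^R-1$ in the completion of $U^{\ot3}$ commutes with
$\DD^{(2)}(h_{i,k})$. It vanishes by (ii) and Lemma \ref{ss:rigid}.

The algebra $U_0$ is free over $\kk[\gamma_i^{\pm1}]$, with a basis which is
homogeneous for the type, and $\gamma_i$ has type $2\alpha_i$. The quotient map
$U_0\to U$ is therefore injective on the elements of any given type. By (i),
$J_0^L=J_0^R$.

Let $U_0^{pol}$ be the algebra with the same presentation as $U_0$, except that the
$\psi^\pm_{i,0}$ are not inverted. It is spanned by
$U^>\kk[\psi^\pm_{i,r}]U^<$, and so embeds into $U_0$. By (i), the equality
$J_0^L=J_0^R$ holds over $U_0^{pol}$. If $\nu$ is antidominant, there is a
homomorphism $U_0^{pol}\to U_\nu$ which sends each generator to its namesake, and in
particular $\psi^-_{i,r}$ to zero for $\nu_i<r\leq0$. It maps $J_0^L,J_0^R$ to
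$J_\nu^L,J_\nu^R$. Hence $\Phi_\nu=1$.

\subsection{The first order term}

We now compute the components of weight $(\alpha_i,0,-\alpha_i)$, dropping the
index $i$. By \eqref{eq:Theta1}, those of $J^L_\nu$ and $J^R_\nu$ are
\begin{gather*}
\kappa^2\sum_{m,n\geq0}E_m\ot F_{-m}E_n\ot F_{-n}
-\kappa\sum_{m\in\Z,\,n\geq0}E_m\ot\psi^-_{n-m}\ot F_{-n}\\
\kappa^2\sum_{m,n\geq0}E_m\ot E_nF_{-m}\ot F_{-n}
-\kappa\sum_{m,n\geq0}E_m\ot\psi^+_{n-m}\ot F_{-n}
\end{gather*}
Their components of height $1$ agree. By \eqref{eq:EF}, the component of $\Phi_\nu$
is thus
\[\kappa\sum_{m<0\leq n,\ n-m\leq\nu_i}E_m\ot\psi^-_{n-m}\ot F_{-n}\]
which is non--zero if $\nu_i>0$. This completes the proof of (3).

\subsection{Height--finiteness}

We argue by induction on $\sum_i\max(0,\nu_i)$, the antidominant case being settled.
Choose $i$ such that $\nu_i>0$, and set $\bar\nu=\nu-\varpi_i^\vee$. Let
$\iota:U_\nu\to U_{\bar\nu}$ be the shift homomorphism which multiplies $E_i(z)$
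and $\psi_i^\pm(z)$ by $1-z^{-1}$. Write $e,f,\Xi$ for $e_1,f_1,\Xi_i(1)$, so that
\begin{equation}\label{eq:Xi}
(e\ot1)(\Theta)=\Xi\cdot(1\ot f)(\Theta)
\end{equation}
The map $\iota$ restricts to $e$ on $U^>$ and to the identity on $U^<$. By
\eqref{eq:DD},
\[(1\ot\iota)\DD=\DD\circ e\ \text{ on }U^>\qquad\text{and}\qquad
(\iota\ot1)\DD=(1\ot f)\DD\ \text{ on }U^<\]
where the right--hand sides are taken for the shift $\bar\nu$. Using \eqref{eq:Xi}
and \eqref{eq:def}, we get
\begin{align*}
(1\ot\iota\ot1)(J^L_\nu)&=\Theta_{12}\cdot(\DD\ot1)(\Xi)\cdot(\DD\ot f)(\Theta)
=(\Delta\ot1)(\Xi)\cdot(1\ot1\ot f)(J^L_{\bar\nu})\\
(1\ot\iota\ot1)(J^R_\nu)&=\Xi_{23}\cdot(1\ot1\ot f)(J^R_{\bar\nu})
\end{align*}
All these expressions converge, since $\iota,e,f$ change the depth by a bounded amount
in each height. Therefore
\begin{equation}\label{eq:rec}
(1\ot\iota\ot1)(\Phi_\nu)=\Xi_{23}\cdot(1\ot1\ot f)(\Phi_{\bar\nu})\cdot
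(\Delta\ot1)(\Xi)^{-1}
\end{equation}
The right--hand side is height--finite, by Lemma \ref{ss:Xi}, Theorem \ref{ss:thmA}
and induction.

Since $\Phi_\nu$ has total degree zero, its homogeneous components of a given height
are distinguished by the degrees of the first and third factors. The map
$1\ot\iota\ot1$ preserves these degrees and is injective. Hence $\Phi_\nu$ is
height--finite.

\subsection{The pentagon}

Applying $\Delta$ to any one factor of $\Phi$ does not decrease the height. For the
middle factor, this holds because, by (i), it involves at most $\hgt\beta$ of the
generators $F_{i,r}$ when the first factor has weight $\beta$. Both sides of (2) are
therefore well defined and height--finite, and their first factors lie in $U^>$.

By (1), both sides conjugate $(\Delta\ot1\ot1)(\Delta\ot1)\Delta$ to
$(1\ot1\ot\Delta)(1\ot\Delta)\Delta$. By \eqref{eq:E}, if $y\in U^>$ then
$\Delta(y)=1\ot y$ modulo terms whose first factor has non--zero weight. Modulo such
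terms, both sides of (2) are thus equal to $1\ot\Phi_{\nu'}$. Lemma \ref{ss:rigid},
applied to their ratio minus $1$, shows that they are equal. This completes the
proof of Theorem \ref{ss:thmB}.

\subsection{The monoidal category}\label{ss:monoidal}

Call a $U_\mu$--module \emph{bounded} if each of its vectors is killed by all elements
of weight $\beta$, for $\hgt\beta$ large enough. Recall that the category
$\mathcal O_\mu$ of \cite{He} consists of the modules which are sums of
finite--dimensional weight spaces for the $\psi^+_{i,0}$, with weights in a finite
union of downward cones. Such modules are bounded.

\begin{cor}
The direct sum over $\mu$ of the categories of bounded $U_\mu$--modules is monoidal,
with tensor product given by $\Delta$ and associativity constraint given by $\Phi$.
It contains $\mathcal O^{sh}=\bigoplus_\mu\mathcal O_\mu$ as a monoidal subcategory.
\end{cor}
\begin{pf}
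The map $\Delta$ preserves weights and the $\psi^+_{i,0}$ are group--like, so both
classes of modules are closed under tensor products. If a term of $\Phi_\nu$ has
large height, then so does the weight of its first or of its second factor. Being
height--finite, $\Phi_\nu^{\pm1}$ therefore acts on any tensor product of three
bounded modules. By Theorem \ref{ss:thmB}, it defines a natural isomorphism which
satisfies the pentagon axiom.

The unit is the character $\varepsilon$ of $U_0$ which kills the $E_{i,r},F_{i,r}$ and
maps $\psi_i^\pm(z)$ to $1$. By \eqref{eq:def}, $(\varepsilon\ot1)\Delta$ and
$(1\ot\varepsilon)\Delta$ are the identity. The triangle axiom holds because
$\Phi_0=1$.
\end{pf}

\section{Proof of Theorem \ref{ss:thmC}}\label{sec:C}

\subsection{Truncated algebras}\label{ss:trunc}

We recall the definitions of \cite[\S\S 6--8]{FT}, up to a rescaling of the generators.
Write $\lambda=\sum_{s=1}^N\varpi^\vee_{i_s}$ and
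$\lambda-\mu=\sum_im_i\alpha_i^\vee$. The algebra $\wU=\wU^\lambda_\mu$ is generated by
central invertible elements $x_1,\dots,x_N$, by the $E_{i,r},F_{i,r}$, and by the
commuting coefficients of series
\[A_i^+(z)=\sum_{r\geq0}A^+_{i,r}z^{-r}\qquad\text{and}\qquad
A_i^-(z)=\sum_{r\leq m_i}A^-_{i,r}z^{-r}\]
with $A^+_{i,0}$ and $A^-_{i,m_i}$ invertible. Conjugation by $A_i^\pm(z)$ multiplies
$E_i(z')$ by $(z-z')/(q_iz-q_i^{-1}z')$ and $F_i(z')$ by the inverse of this function,
and fixes the other currents. The remaining relations are those of $U_\mu$, where
\begin{equation}\label{eq:A}
\psi_i^\pm(z)=\prod_{s:\,i_s=i}(1-x_s/z)\cdot
\frac{\prod_{j\neq i}\prod_{p=1}^{-c_{ji}}A_j^\pm(q_j^{-c_{ji}-2p}z)}
{A_i^\pm(z)A_i^\pm(q_i^{-2}z)}
\end{equation}
Take logarithms in \eqref{eq:A} and invert the quantum Cartan matrix. This shows that
$\wU$ is generated by the image of $U_\mu$ together with the $x_s$, $A^+_{i,0}$,
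$A^-_{i,m_i}$ and their inverses.

The algebra $\widetilde\A^\lambda_\mu$ is the quotient of $\wU$ by the relations
\begin{equation}\label{eq:tr}
A_i^+(z)=A_i^-(z)\qquad\text{and}\qquad A^+_{i,0}A^-_{i,m_i}=(-1)^{m_i}
\end{equation}

Let $\mathbb K$ be the field of rational functions in the $x_s$ and in variables
$w_{i,r}^{1/2}$, $1\leq r\leq m_i$. Let $\Lambda$ be the lattice generated by the
automorphisms $D_{i,r}$ of $\mathbb K$ which multiply $w_{i,r}^{1/2}$ by $q_i$ and fix the
other variables. Let $\mathbb L\supset\mathbb K$ be a field to which the action of
$\Lambda$ extends, and set $\delta(z)=\sum_{n\in\Z}z^n$. We say that a homomorphism
$\rho:\wU\to\mathbb L\rtimes\Lambda$ is \emph{of GKLO type} if $\rho(x_s)=x_s$ and
\begin{gather*}
\rho(A_i^\pm(z))=\prod_rw_{i,r}^{-1/2}(1-w_{i,r}/z)\\
\rho(E_i(z))=\sum_r\delta(w_{i,r}/z)X_{i,r},\qquad
\rho(F_i(z))=\sum_r\delta(q_i^2w_{i,r}/z)Z_{i,r}
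\end{gather*}
for some $X_{i,r}\in\mathbb LD_{i,r}^{-1}$ and $Z_{i,r}\in\mathbb LD_{i,r}$. By
\cite[Thm.~7.1]{FT}, which extends \cite{GKLO}, such a homomorphism exists with
$\mathbb L=\mathbb K$. Its image is the algebra $\A^\lambda_\mu$.

\subsection{Uniqueness of the difference operator representation}\label{ss:GKLO}

\begin{lem}
All homomorphisms of GKLO type have the same kernel.
\end{lem}
\begin{pf}
Delta functions supported at distinct points are linearly independent over $\mathbb L$.
Consider the coefficient of $\delta(w_{i,r}/z)\delta(w_{i,r}/z')$ in the part of
$\rho[E_i(z),F_i(z')]$ which lies in $\mathbb L$. By \eqref{eq:EF}, it shows that
$X_{i,r}Z_{i,r}$ is the residue at $z=w_{i,r}$ of $\psi_i(z)/\kappa_iz$, where $\psi_i$ is
the rational function given by \eqref{eq:A}. This is a non--zero element of $\mathbb K$
which does not depend on $\rho$. In particular, $X_{i,r}$ is invertible. For
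$(i,r)\neq(j,s)$, relation \eqref{eq:EE} gives
\[(w_{i,r}-q_i^{c_{ij}}w_{j,s})X_{i,r}X_{j,s}=
(q_i^{c_{ij}}w_{i,r}-w_{j,s})X_{j,s}X_{i,r}\]

The ordered monomials in the $X_{i,r}^{\pm1}$ lie over distinct elements of $\Lambda$. They
are therefore a $\mathbb K$--basis of a subalgebra, whose multiplication table is
independent of $\rho$. The image of $\rho$ lies in this subalgebra, and the images of the
generators are given by formulae which are independent of $\rho$.
\end{pf}

\subsection{Gradings}

Define degrees in $\frac12\Z$ on $\wU$ by
\[\deg x_s=1,\qquad\deg E_{i,r}=r,\qquad\deg A^\pm_{i,r}=r-m_i/2,\qquad
\deg F_{i,r}=r+n_i\]
where $n_i=\frac12\sum_jc_{ji}m_j$. Then $\deg\psi^\pm_{i,r}=r+n_i$, and the relations
\eqref{eq:tr} are homogeneous.

Compose a homomorphism of GKLO type with the automorphism of $\wU$ which multiplies the
elements of degree $d$ by $t^{2d}$, where $t\in\kk^\times$. After rescaling the
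$w_{i,r}^{1/2}$ by $t^{-1}$ and the $x_s$ by $t^{-2}$, the result is again of GKLO type. The
same holds for automorphisms which rescale the weight spaces. By Lemma \ref{ss:GKLO},
$\A^\lambda_\mu$ is graded by degrees and weights. The completions of
\ref{ss:completions} therefore make sense for both truncations.

On $U_\mu$, the new degree differs from the old one by a linear function of the type. If
$y$ is a generator of $U_\mu$, the first factors of all terms of $\DD(y)$ have the same
type, and the first factors of $\Theta$ have type zero. So \eqref{eq:def} remains valid
when depths are computed with the new degrees.

\subsection{End of the proof}

Distribute the variables $x_s$ between $\wU'=\wU^{\lambda'}_{\mu'}$ and
$\wU''=\wU^{\lambda''}_{\mu''}$. Extend $\DD$ to $\wU$ by
$\DD(A_i^\pm(z))=A_i^\pm(z)\ot A_i^\pm(z)$, sending each $x_s$ to its copy in $\wU'$ or
$\wU''$. This is compatible with the relations, since \eqref{eq:A} is multiplicative.
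Extend $\Delta$ by \eqref{eq:def}. The images under $\DD$ of $x_s$, $A^+_{i,0}$ and
$A^-_{i,m_i}$ commute with $\Theta$. By \ref{ss:trunc} and Theorem \ref{ss:thmA}, $\Delta$
maps $\wU$ to $\wU'\ot\wU''$.

Equation \eqref{eq:def} persists in the completed tensor product of any two graded
quotients of $\wU'$ and $\wU''$. After passing to such quotients, $\Delta$ and $\DD$
therefore have the same kernel. Clearly $\DD$ respects the relations \eqref{eq:tr}. This
gives the first homomorphism of Theorem \ref{ss:thmC}.

For the second, let $\rho',\rho''$ be the homomorphisms defining
$\A^{\lambda'}_{\mu'},\A^{\lambda''}_{\mu''}$. Let $\mathbb K'$ be the field of rational
functions in the variables of both. For a new variable $\zeta^{1/2}$, set
\[\rho_\zeta(y)=\sum_d\zeta^d\,(\rho'\ot\rho'')(\DD(y)_d)\]
where $\DD(y)_d$ is the component of depth $d$. This is a homomorphism, and it has the same
kernel as $\DD$ followed by the projection to the completion of
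$\A^{\lambda'}_{\mu'}\ot\A^{\lambda''}_{\mu''}$.

Let $\mathbb L=\mathbb K'(\!(\zeta^{1/2})\!)$. Embed $\mathbb K$ into $\mathbb L$ by sending
its variables to the $\zeta x'_s$ and $(\zeta w'_{i,r})^{1/2}$ from the first factor, and
the $x''_s$ and $(w''_{i,r})^{1/2}$ from the second. We have
\begin{align*}
\rho_\zeta(A_i^\pm(z))&=\zeta^{-m'_i/2}\rho'(A_i^\pm(z/\zeta))\ot\rho''(A_i^\pm(z))\\
\rho_\zeta(E_i(z))&=1\ot\rho''(E_i(z))+\rho'(E_i(z/\zeta))\ot\rho''(\psi_i^-(z))\\
\rho_\zeta(F_i(z))&=\zeta^{n_i'}\bigl(\rho'(F_i(z/\zeta))\ot1+
\rho'(\psi_i^+(z/\zeta))\ot\rho''(F_i(z))\bigr)
\end{align*}
The delta functions evaluate $\rho''(\psi_i^-(z))$ at $z=\zeta w'_{i,r}$, and
$\rho'(\psi_i^+(z/\zeta))$ at $z=q_i^2w''_{i,r}$. Both values lie in $\mathbb L$. Hence
$\rho_\zeta$ is of GKLO type. By Lemma \ref{ss:GKLO},
\[\Ker\bigl((\rho'\ot\rho'')\circ\Delta\bigr)=\Ker\rho_\zeta=
\Ker\bigl(\wU\to\A^\lambda_\mu\bigr)\]
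So $\Delta$ descends to $\A^\lambda_\mu$, and is injective there. This completes the proof
of Theorem \ref{ss:thmC}.

\subsection{Quantum tori}\label{ss:torus}

Let $\mathbb T_i$ be the quantum torus generated by invertible elements $w^{1/2},D$ subject
to $Dw^{1/2}=q_iw^{1/2}D$.

\begin{cor}
There is an embedding of algebras
\[\A^\lambda_\mu\hookrightarrow\kk[x_1^{\pm1},\dots,x_N^{\pm1}]\ot
\bigotimes_{i\in\bfI}\mathbb T_i^{\ot m_i}\]
\end{cor}
\begin{pf}
By Theorem \ref{ss:thmC}, $\A^\lambda_\mu$ embeds into
$\A^\lambda_\lambda\ot\bigotimes_i(\A^0_{-\alpha_i^\vee})^{\ot m_i}$. The first factor is
$\kk[x_s^{\pm1}]$. For $\A^0_{-\alpha_i^\vee}$ there is a single variable $w$, and we may
rescale $X$ so that $X=D^{-1}$. By \eqref{eq:A}, $\psi_i(z)=w/((1-w/z)(1-q_i^2w/z))$, so
$XZ$ is a scalar multiple of $w$. Hence $\A^0_{-\alpha_i^\vee}\subset\mathbb T_i$.
\end{pf}

\begin{thebibliography}{FKPRW}

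\bibitem[Be1]{Be1} J.~Beck, \emph{Braid group action and quantum affine algebras},
Comm. Math. Phys. \textbf{165} (1994), 555--568.

\bibitem[Be2]{Be2} J.~Beck, \emph{Convex bases of PBW type for quantum affine algebras},
Comm. Math. Phys. \textbf{165} (1994), 193--199.

\bibitem[Da]{Da} I.~Damiani, \emph{La $R$-matrice pour les alg\`ebres quantiques de type
affine non tordu}, Ann. Sci. \'Ecole Norm. Sup. \textbf{31} (1998), 493--523.

\bibitem[EKP]{EKP} B.~Enriquez, S.~Khoroshkin and S.~Pakuliak, \emph{Weight functions and
Drinfeld currents}, Comm. Math. Phys. \textbf{276} (2007), 691--725.

\bibitem[FKPRW]{FKPRW} M.~Finkelberg, J.~Kamnitzer, K.~Pham, L.~Rybnikov and A.~Weekes,
\emph{Comultiplication for shifted Yangians and quantum open Toda lattice}, Adv. Math.
\textbf{327} (2018), 349--389.

\bibitem[FT]{FT} M.~Finkelberg and A.~Tsymbaliuk, \emph{Multiplicative slices, relativistic
Toda and shifted quantum affine algebras}, Progr. Math. \textbf{330} (2019), 133--304.

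\bibitem[FH]{FH} E.~Frenkel and D.~Hernandez, \emph{Baxter's relations and spectra of quantum
integrable models}, Duke Math. J. \textbf{164} (2015), 2407--2460.

\bibitem[GTL]{GTL} S.~Gautam and V.~Toledano Laredo, \emph{An abelian formula for the quantum
Weyl group action of the coroot lattice}, arXiv preprint (2025).

\bibitem[GTLW]{GTLW} S.~Gautam, V.~Toledano Laredo and C.~Wendlandt, \emph{The meromorphic
$R$-matrix of the Yangian}, Progr. Math. \textbf{340} (2021), 201--269.

\bibitem[GHL]{GHL} C.~Geiss, D.~Hernandez and B.~Leclerc, \emph{Representations of shifted
quantum affine algebras and cluster algebras II}, arXiv:2610.37184.

\bibitem[GKLO]{GKLO} A.~Gerasimov, S.~Kharchev, D.~Lebedev and S.~Oblezin, \emph{On a class of
representations of quantum groups}, Contemp. Math. \textbf{391} (2005), 101--110.

\bibitem[He]{He} D.~Hernandez, \emph{Representations of shifted quantum affine algebras}, Int.
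Math. Res. Not. (2023), no.~13, 11035--11126.

\bibitem[HZ]{HZ} D.~Hernandez and H.~Zhang, \emph{Shifted Yangians and polynomial
$R$-matrices}, Publ. Res. Inst. Math. Sci. \textbf{60} (2024), 1--69.

\bibitem[KLLPW]{KLLPW} J.~Kamnitzer, A.~Labelle, A.~Leroux-Lapierre, T.~Pinet and A.~Weekes,
\emph{Category $\mathcal O$ for truncated shifted Yangians and the bi-infinite Bott--Samelson
variety}, arXiv:2607.04480.

\bibitem[KT]{KT} S.~Khoroshkin and V.~Tolstoy, \emph{Twisting of quantum (super)algebras.
Connection of Drinfeld's and Cartan--Weyl realizations for quantum affine algebras},
arXiv:hep-th/9404036.

\bibitem[Lu]{Lu} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[Ne]{Ne} A.~Negu\c{t}, \emph{A new new coproduct on quantum loop algebras}, preprint
(2026).

\bibitem[SS]{SS} G.~Schrader and A.~Shapiro, \emph{$K$-theoretic Coulomb branches of quiver
gauge theories and cluster varieties}, arXiv:1910.03186.

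\bibitem[Zh]{Zh} H.~Zhang, \emph{Theta series for quantum loop algebras and Yangians}, Comm.
Math. Phys. \textbf{405} (2024).

\end{thebibliography}

\end{document}
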